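# Exact decay of correlations for the infinite-horizon Lorentz gas: Dettmann's dynamical conjecture in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotics of the correlation function of the planar periodic Lorentz flow with infinite horizon, for all Hölder observables. For mean-zero observables, the orbits that collide at least once contribute $O(t^{-3/2})$, and this exponent is sharp. This proves Dettmann's third conjecture for planar gases with disjoint scatterers. The velocity autocorrelation function equals $At^{-1}+Bt^{-3/2}+O(t^{-13/8+\epsilon})$, with explicit $A,B>0$.

## 1. Introduction

Consider a periodic array of convex scatterers in the plane, with finitely many per cell. The scatterers have disjoint closures and $C^3$ boundaries of positive curvature. Let $Q$ be their complement modulo the lattice. The billiard flow $\Phi^t$ on $M=Q\times S^1$ preserves normalized volume $\mu$. Let $N_t$ be the number of collisions in $(0,t]$, and put
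$$C_{f,g}(t)=\int f\cdot g\circ\Phi^t\,d\mu .$$

A *corridor* is a maximal open strip in the plane that meets no scatterer. There are finitely many up to lattice translation. We assume *infinite horizon*: there is at least one corridor. Then $\mu(N_t=0)\asymp 1/t$.

We write $a\ll b$ for $a=O(b)$, and $\epsilon>0$ is arbitrary.

### Previous results

Friedman and Martin [FM] and Matsuoka and Martin [MM] predicted that the velocity autocorrelation function decays like $1/t$. Dettmann [De, Conjecture 3] conjectured that, for all mean-zero Hölder $f,g$,
$$\int_{\{N_t\ge1\}}f\cdot g\circ\Phi^t\,d\mu=o\big(\mu(N_t=0)\big).\tag{1}$$
Nándori, Szász and Varjú [NSV] proved Dettmann's other two conjectures, which are geometric, and left this one open.

The best previous result I know is due to Bálint, Butterley and Melbourne [BBM]. They prove $C_{f,g}(t)=O(1/t)$ when one observable has sufficiently many derivatives along the flow. They show indirectly that this rate cannot be improved, but obtain no asymptotics. Their smoothness condition excludes the velocity, and they leave even the upper bound for Hölder observables as an open problem [BBM, Remark 1.1(b)].

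Exact asymptotics were known for certain billiard *maps* [BMT] and expanding *semiflows* [MT], for observables of restricted support.

### New results

For a corridor $H$, let $d_H$ be its width and $\ell_He_H$ a shortest lattice vector parallel to it, with $|e_H|=1$. Write
$$H=\{o_H+xe_H+yn_H: x\in\mathbb R,\ 0<y<d_H\},$$
where $n_H$ is a unit normal. For $e=\pm e_H$ define
$$f_{H,e}(x)=\int_0^{d_H}f(o_H+xe+yn_H,\,e)\,dy,$$
$$a_{f,g}(t)=\frac1{2\pi|Q|}\sum_H\sum_{e=\pm e_H}\int_0^{\ell_H}f_{H,e}(x)\,g_{H,e}(x+t)\,dx .$$
The function $a_{f,g}$ is quasi-periodic and in general not constant.

**Theorem 1.** Let $f,g$ be mean-zero $\eta$-Hölder functions on $Q\times S^1$, where $0<\eta\le1$. No matching condition at collisions is imposed. As $t\to\infty$:

(a) $\displaystyle C_{f,g}(t)=\int_{\{N_t\le1\}}f\cdot g\circ\Phi^t\,d\mu+O(t^{-13/8+\epsilon})$.

(b) $\displaystyle \int_{\{N_t\ge1\}}f\cdot g\circ\Phi^t\,d\mu=O(t^{-3/2})$. In particular, (1) holds.

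(c) $\displaystyle C_{f,g}(t)=a_{f,g}(t)\,t^{-1}+O(t^{-1-\min\{\eta,1/2\}})$.

Let $\mathcal T_H$ be the set of points where scatterers touch the two boundary lines of $H$, modulo translation by $\ell_He_H$. For $p\in\mathcal T_H$, let $\kappa_p$ be the curvature at $p$. Let $\ell_p^\pm$ be the distances from $p$ to the two neighbouring tangency points on the same line. Set
$$A_H=\frac{\ell_Hd_H^2}{\pi|Q|},\qquad B_H=\frac{\sqrt2\,d_H^{5/2}}{3\pi|Q|}\sum_{p\in\mathcal T_H}\frac{\sqrt{\ell_p^-}+\sqrt{\ell_p^+}}{\sqrt{\kappa_p}} .$$

**Theorem 2.** Let $\mathbf v_t$ be the velocity at time $t$. Then
$$\int\mathbf v_0\otimes\mathbf v_t\,d\mu=\sum_H\Big(\frac{A_H}t+\frac{B_H}{t^{3/2}}\Big)e_H\otimes e_H+O(t^{-13/8+\epsilon}).$$
The exponent $3/2$ in Theorem 1(b) is sharp for every table. With $A=\sum A_H$, $B=\sum B_H$ and some constant $c_0$, the mean square displacement is
$$2A\,t\log t+c_0t-8B\sqrt t+O(t^{3/8+\epsilon}).$$

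Dettmann also formulated (1) for overlapping scatterers and in higher dimensions. Those cases are not treated here.

### Method

The starting point is Melbourne's method for invertible systems with infinite measure [M]. He replaces the observables by approximations of depth $k$, which after a shift depend only on the future. He carries these through the renewal decomposition at a cost polynomial in $k$, and takes $k$ logarithmic in time to obtain rates.

We apply this idea to a finite-measure flow, approximating in the flow direction as well. To handle observables that are merely Hölder, we prove that the temporal distance function of the billiard has an absolutely continuous law. This gives a short proof of a strong high-frequency estimate. The problem then reduces to orbits with $O(\log t)$ collisions, which we treat geometrically.

The decomposition by number of returns goes back to Pollicott [P], and the gain from zero means to Gouëzel [G]. The frequency-dependent norm is Dolgopyat's [Do]. The identification of temporal distance with area is classical [CM, Chapter 6]. Estimates related to Lemma 8 appear in [SV, CD].

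## 2. A renewal theorem for suspension flows

Let $\mathcal A$ be countable, and let $\sigma$ be the shift on $\Omega=\mathcal A^{\mathbb Z}$. Write $\omega=\xi.x$, with past $\xi=(\omega_i)_{i<0}$ and future $x=(\omega_i)_{i\ge0}$. Let $P$ be an invariant probability, with expectation $\mathbb E$ and marginals $P^-,P^+$ on pasts and futures. Write $\omega\sim_k\omega'$ if $\omega_i=\omega_i'$ for $|i|\le k$.

Fix $\rho\in(0,1)$ and give the futures the metric $\rho^{\min\{i:x_i\ne x_i'\}}$. Let $\mathcal B$ be the algebra of complex Lipschitz functions of the future, with norm $\|h\|=|h|_\infty+\operatorname{Lip}h$. Let $\varphi:\Omega\to(0,\infty)$ be a roof function, and put $\varphi_n=\sum_{0\le j<n}\varphi\circ\sigma^j$. We assume the following.

**(A1)** The functions $p_a(x)=P(\omega_{-1}=a\mid x)$ are positive, and $\sup_a\operatorname{Lip}(\log p_a)<\infty$.

**(A2)** We have $\inf\varphi>0$ and $\varphi\in L^q$ for all $q<2$. Also $|\varphi(\omega)-\varphi(\omega')|\ll\rho^k$ whenever $\omega\sim_k\omega'$, $k\ge0$.

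**(A3)** Under $P^-\times P^-\times P^+\times P^+$, the temporal distance
$$D(\xi,\xi',x,x')=\sum_{j\in\mathbb Z}\big[\varphi\sigma^j(\xi.x)-\varphi\sigma^j(\xi.x')-\varphi\sigma^j(\xi'.x)+\varphi\sigma^j(\xi'.x')\big]$$
has an absolutely continuous law.

The series converges geometrically by (A2).

Call a bounded measurable $v:\Omega\times\mathbb R\to\mathbb R$ *admissible* if it vanishes unless $0\le u<\varphi(\omega)$ and
$$\int|v(\omega,u+z)-v(\omega',u)|\,du\ll\varphi(\omega)(|z|+\rho^k)^\eta\qquad(\omega\sim_k\omega',\ z\in\mathbb R).\tag{2}$$
Call it *centred* if $\mathbb E\int v\,du=0$.

The correlation of $v,w$ under the suspension flow is $(\mathbb E\varphi)^{-1}\sum_{n\ge0}J_n(t)$, where
$$J_n(t)=\mathbb E\int v(\omega,u)\,w(\sigma^n\omega,u+t-\varphi_n(\omega))\,du .$$
The term $J_n$ comes from orbits that return exactly $n$ times to the base.

**Theorem 3.** Assume (A1)–(A3). If $v,w$ are admissible and centred, then $\sum_{n\ge1}J_n(t)=O(t^{-2+\epsilon})$.

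Fix $q\in(3/2,2)$ for the rest of this section.

### 2.1 Preliminaries

For a word $a$ of length $n$, let $p_a(x)$ be the conditional probability that $\omega_{-n}\dots\omega_{-1}=a$. By (A1), $p_a\asymp P[a]$ and $\|p_a\|\ll P[a]$, uniformly in $a$ and $n$. Hence
$$P\asymp P^-\times P^+.\tag{3}$$
The operator $Lh(x)=\sum_{a\in\mathcal A}p_a(x)h(ax)$ has a spectral gap on $\mathcal B$ [AD]. That is, $\|L^nh-\int h\,dP^+\|\ll\rho_1^n\|h\|$ for some $\rho_1<1$.

Put $\varphi^*(a)=1+\sup_{\omega_0=a}\varphi$, and regard $\varphi^*$ as a function of $\omega_0$. Then $\varphi^*\asymp\varphi$.

We use Sinai's coboundary construction. Fix a past $\xi^0$ and set
$$\chi(\xi.x)=\sum_{j\ge0}\big[\varphi\sigma^j(\xi.x)-\varphi\sigma^j(\xi^0.x)\big],\qquad \psi=\varphi-\chi+\chi\circ\sigma .$$
Then $\chi$ is bounded and $\psi$ depends only on the future. Splitting the series at $j=k/2$ gives $|\chi(\omega)-\chi(\omega')|\ll\rho^{k/2}$ for $\omega\sim_k\omega'$.

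Replace $\rho$ by $\sqrt\rho$, which preserves all the hypotheses. The Birkhoff sums of $\psi$ then satisfy $\operatorname{Lip}\psi_n(a\,\cdot)\ll1$, uniformly in $n$ and $a\in\mathcal A^n$. Define $L_bh=L(e^{-ib\psi}h)$, so that
$$L_b^nh(x)=\sum_{a\in\mathcal A^n}p_a(x)e^{-ib\psi_n(ax)}h(ax).$$
For some $C_0\ge1$ this gives
$$|L_b^nh|_\infty\le|h|_\infty,\qquad \operatorname{Lip}(L_b^nh)\le C_0(1+|b|)|h|_\infty+\rho^n\operatorname{Lip}h.\tag{4}$$
Put
$$\|h\|_b=\max\Big\{|h|_\infty,\ \frac{\operatorname{Lip}h}{4C_0(1+|b|)}\Big\}.$$
By (4), $\|L_b^n\|_b\le2$ for all $n$.

### 2.2 Frequencies away from zero

**Lemma 4.** For every $b_1>0$ there is $c>0$ such that
$$\|L_b^m\|_b\ll e^{-cm/\log(2+|b|)}\qquad(|b|\ge b_1,\ m\ge0).$$

*Proof.* By (A3) and the Riemann–Lebesgue lemma, the characteristic function $\widehat D(b)=\int e^{-ibD}$ satisfies $\sup_{|b|\ge b_1}|\widehat D(b)|<1$.

Let $n=\lceil K\log(2+|b|)\rceil$ and $\|h\|_b\le1$. Put $\varepsilon=1-\int|L_b^nh|\,dP^+$. Choose a measurable $\theta(x)$ of modulus one with $\theta L_b^nh=|L_b^nh|$. Write $\xi_n$ for the last $n$ symbols of $\xi$, and set
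$$Z(\xi,x)=\theta(x)e^{-ib\psi_n(\xi_nx)}h(\xi_nx).$$
Then $|Z|\le1$ and $\mathbb EZ=1-\varepsilon$, so $\mathbb E|1-Z|^2\le2\varepsilon$. By (3),
$$\int|1-Z|\,d(P^-\times P^+)\ll\sqrt\varepsilon.\tag{5}$$

Replacing $\varphi$ by $\psi$ does not change $D$, because the coboundary telescopes. After this replacement the terms with $j\ge0$ vanish. Thus
$$D=\psi_n(\xi_nx)-\psi_n(\xi_nx')-\psi_n(\xi_n'x)+\psi_n(\xi_n'x')+O(\rho^n).$$
Also $|h(\xi_nx)-h(\xi_nx')|\ll(1+|b|)\rho^n$. Therefore
$$Z(\xi,x)\overline{Z(\xi,x')}\,\overline{Z(\xi',x)}Z(\xi',x')=e^{-ibD}|Z(\xi,x)|^2|Z(\xi',x)|^2+O\big((1+|b|)\rho^n\big).$$
Integrating and using (5), we obtain
$$|1-\widehat D(b)|\ll\sqrt\varepsilon+(1+|b|)\rho^n .$$
For all large $K$ this forces $\varepsilon\ge\varepsilon_0$, where $\varepsilon_0\in(0,1)$ is independent of $h,b,K$.

The spectral gap of $L$ now gives, for large $K$,
$$|L_b^{2n}h|\le L^n|L_b^nh|\le1-\varepsilon_0+O\big((1+|b|)\rho_1^n\big)\le1-\varepsilon_0/2 .$$
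By (4), the Lipschitz part of $\|L_b^{2n}h\|_b$ is at most $\frac14+\rho^{2n}\le\frac12$. So $\|L_b^{2n}\|_b\le1-\varepsilon_0/2$, and the lemma follows by iteration. ∎

### 2.3 Frequencies near zero

Here $C^q$ means $C^1$ with $(q-1)$-Hölder derivative. Suppose that $h\in\mathcal B$ is real, $\operatorname{Lip}h\ll1$ and $|h|_\infty\ll K$, where $K\ge1$. For $j=0,1,2$, the $j$th derivative of $b\mapsto e^{-ibh}\in\mathcal B$ is $O(K^j)$ on $[-1,1]$. By interpolation,
$$\|b\mapsto e^{-ibh}\|_{C^q([-1,1],\mathcal B)}\ll K^q.\tag{6}$$
Since $\sum_aP[a]\varphi^*(a)^q<\infty$, the family $b\mapsto L_b$ is $C^q$ on $[-1,1]$.

Perturbation of the simple eigenvalue $1$ gives $b_0\in(0,1)$ and $\rho_2<1$ such that
$$L_b^m=\lambda_b^m\Pi_b+O(\rho_2^m)\qquad(|b|\le b_0).\tag{7}$$
The eigenvalue $\lambda_b$ and the rank-one projection $\Pi_b$ are $C^q$. Moreover $\lambda_0=1$, $\lambda_0'=-i\mathbb E\varphi$ and $\Pi_0h=\int h\,dP^+$. By Lemma 4, $|\lambda_b|<1$ for $b\ne0$.

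Shrink $b_0$ so that $|1-\lambda_b|\gg|b|$ and $|\int\Pi_b1\,dP^+|\ge\frac12$. Fix a smooth cutoff $\Theta$, supported in $(-b_0,b_0)$ and equal to $1$ near $0$.

Write $\widehat\alpha(b)=\int e^{-ibs}\alpha(s)\,ds$ and $\langle s\rangle=1+|s|$. For $p>1$, let $\mathcal R_p$ be the space of transforms with
$$\|\widehat\alpha\|_{\mathcal R_p}:=\sup_s\langle s\rangle^p|\alpha(s)|<\infty.$$

**Lemma 5.**

(i) $\|F_1F_2\|_{\mathcal R_p}\ll\|F_1\|_{\mathcal R_p}\|F_2\|_{\mathcal R_p}$.

(ii) If $F$ is supported in $[-1,1]$, then $\|F\|_{\mathcal R_q}\ll\|F\|_{C^q}$.

(iii) The function $\Theta(b)\,b/(1-\lambda_b)$ belongs to $\mathcal R_p$ for $1<p<q$.

(iv) If $F_1(0)=F_2(0)=0$, then $\|F_1F_2/b\|_{\mathcal R_{2q-2}}\ll\|F_1\|_{\mathcal R_q}\|F_2\|_{\mathcal R_q}$.

*Proof.* Part (i) follows from $\langle\cdot\rangle^{-p}*\langle\cdot\rangle^{-p}\ll\langle\cdot\rangle^{-p}$.

For compactly supported, absolutely continuous $F$, integration by parts and a shift by half a period give
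$$\Big|\int e^{ibs}F(b)\,db\Big|\le\frac1{2|s|}\int|F'(b+\pi/s)-F'(b)|\,db.\tag{8}$$
This proves (ii).

For (iii), put $m(b)=(1-\lambda_b)/b=-\int_0^1\lambda'_{ub}\,du$. This function is $(q-1)$-Hölder and bounded away from zero, and $m'=-(\lambda'+m)/b$ for $b\neq0$. Hence $F=\Theta/m$ has derivative $E(b)/b$, where $E$ is compactly supported, $(q-1)$-Hölder and zero at $0$. It follows that
$$|F'(b)|\ll|b|^{q-2},\qquad |F'(b+z)-F'(b)|\ll|z|^{q-1}/|b|\quad(|b|\ge2|z|).$$
So (8) is $O(|s|^{-q}\log|s|)$ for large $|s|$, which proves (iii).

For (iv), let $F_i=\widehat\alpha_i$ have norm one, and put $I(s)=\int_{-\infty}^s\alpha_1$. Since $\int\alpha_1=0$, we have $|I(s)|\ll\langle s\rangle^{1-q}$. The function $I*\alpha_2\in L^2$ has transform $F_1F_2/(ib)$. Since $\int\alpha_2=0$,
$$(I*\alpha_2)(s)=\int\big(I(s-u)-I(s)\big)\alpha_2(u)\,du .$$
For $|u|\le|s|/2$ the difference is $O(|u|\langle s\rangle^{-q})$. For $|u|>|s|/2$ it is $O(\langle s-u\rangle^{1-q}+\langle s\rangle^{1-q})$. Each region contributes $O(\langle s\rangle^{2-2q})$. ∎

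### 2.4 Proof of Theorem 3

For large $t$ set
$$\delta=t^{-3/\eta},\qquad k=\lceil\log\delta/\log\rho\rceil,\qquad n_0=\lceil\log^3t\rceil .$$

**Step 1: few returns.** The $u$-integral defining $J_n(t)$ vanishes unless $\varphi_{n+1}>t$. It is always $O(\min\{\varphi,\varphi\circ\sigma^n\})$. So for $n\ge1$,
$$|J_n(t)|\ll\sum_{j=0}^n\mathbb E\big[\min\{\varphi^*,\varphi^*\circ\sigma^n\}\,1_{\{\varphi^*\circ\sigma^j>t/(n+1)\}}\big]\ll n^3t^{-q}.\tag{9}$$
For the last inequality, bound the minimum by a term whose index differs from $j$, then use (3) and Markov's inequality. This step uses only the boundedness and supports of $v,w$. The terms with $1\le n\le n_0$ contribute $O(n_0^4t^{-q})$.

**Step 2: approximation.** Put
$$V(\omega,s)=v(\omega,\varphi(\omega)+\chi(\sigma\omega)-s),\qquad W(\omega,s)=w(\omega,s+\chi(\omega)).$$
A change of variable gives, with convolution in $s$,
$$J_n(t)=\mathbb E\Big[\big(V(\omega,\cdot)*W(\sigma^n\omega,\cdot)\big)\big(t-\psi_{n-1}(\sigma\omega)\big)\Big].\tag{10}$$
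Let $V_k,W_k$ be the conditional expectations of $V,W$ given $\omega_{-k},\dots,\omega_k$. They are bounded and *still centred*. They vanish unless $-C\le s\le\varphi^*(\omega_0)+C$, with $C$ independent of $k$.

Let $\zeta$ be a smooth probability density supported in $[-1,1]$, and put $\zeta_\delta=\delta^{-1}\zeta(\cdot/\delta)$. Define $J_n^*$ by (10), with $V_k$ and $W_k*\zeta_\delta$ in place of $V$ and $W$. By (2),
$$|J_n(t)-J_n^*(t)|\ll\mathbb E\|V-V_k\|_{L^1(ds)}+\mathbb E\|W-W_k*\zeta_\delta\|_{L^1(ds)}\ll\delta^\eta=t^{-3}.$$
Both $J_n(t)$ and $J_n^*(t)$ vanish for $n>Ct$, since $\psi_n\ge n\inf\varphi-2|\chi|_\infty$. The total error is therefore $O(t^{-2})$.

It remains to bound $\sum_{n>n_0}J_n^*(t)$. Summing over words $a=a_{-k}\dots a_k$, define a function $\mathcal V_b\in\mathcal B$ and a functional $\mathcal W_b$ by
$$\mathcal V_b(x)=\sum_a\widehat V_k(a,b)\,p_a(x)\,e^{-ib\psi_k(a_1\dots a_kx)},$$
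$$\mathcal W_b(h)=\sum_a\widehat W_k(a,b)\int_{[a]}h\,e^{-ib\psi_k}\,dP^+ .$$
Here $[a]$ is the set of futures beginning with $a$. Split $\sum_{j=1}^{n-1}\psi\circ\sigma^j$ into its first $k$ terms, its last $k$ terms, and the rest. For $n>2k$ this yields
$$\widehat{J_n^*}(b)=\widehat\zeta(\delta b)\,\mathcal W_b\big(L_b^{n-2k-1}\mathcal V_b\big).\tag{11}$$
Since $|\widehat V_k(a,b)|+|\widehat W_k(a,b)|\ll\varphi^*(a_0)$, we have $\|\mathcal V_b\|_b\ll1$ and $|\mathcal W_b(h)|\ll|h|_\infty$.

Each $J_n^*$ is continuous and integrable, with integrable transform. We apply Fourier inversion and split the integral using $1=(1-\Theta^4)+\Theta^4$.

**Step 3: frequencies away from zero.** On the support of $1-\Theta^4$, Lemma 4 gives
$$\sum_{n>n_0}|\widehat{J_n^*}(b)|\ll|\widehat\zeta(\delta b)|\,\log(2+|b|)\,e^{-c'n_0/\log(2+|b|)}$$
for some $c'>0$. For $|b|\le\delta^{-2}$, the exponential is at most $e^{-c''\log^2t}$. For $|b|>\delta^{-2}$, we have $|\widehat\zeta(\delta b)|\ll|\delta b|^{-6}\le|b|^{-3}$. The integral over $b$ is therefore $O(t^{-2})$.

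**Step 4: frequencies near zero.** Insert (7) in (11). The remainder contributes $O(\rho_2^{n_0-2k})$. Since $\Pi_b$ has rank one,
$$\Theta^2\,\mathcal W_b(\Pi_b\mathcal V_b)=\frac{F_1F_2}{\int\Pi_b1\,dP^+},\qquad F_1=\Theta\int\Pi_b\mathcal V_b\,dP^+,\quad F_2=\Theta\,\mathcal W_b(\Pi_b1).$$
Centring gives $F_1(0)=F_2(0)=0$.

We claim that the approximation has only polynomial cost in $k$:
$$\|F_1\|_{\mathcal R_q}+\|F_2\|_{\mathcal R_q}\ll k^q.\tag{12}$$
The term of $F_1$ indexed by $a$ is a product of two factors. The first is $\widehat V_k(a,\cdot)$, whose $\mathcal R_q$ norm is $O(\varphi^*(a_0)^q)$ by the support bound. The second is supported in $[-1,1]$, and by (6) its $C^q$ norm is $O\big(P[a](\sum_{j=1}^k\varphi^*(a_j))^q\big)$. Lemma 5(i),(ii) and (3) give
$$\|F_1\|_{\mathcal R_q}\ll\mathbb E\Big[(\varphi^*)^q\Big(\sum_{j=1}^k\varphi^*\circ\sigma^j\Big)^q\Big]\ll k^q .$$
The same argument, with $j=-k,\dots,-1$, applies to $F_2$. This proves (12).

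Functions in $\mathcal R_q$ are $\frac12$-Hölder, so $F_1F_2/b$ is bounded. The partial sums of $\sum_m\lambda_b^m$ are $O(1/|b|)$. We may therefore sum over $n>n_0$ under the integral sign. The result is the inverse transform, evaluated at $t$, of
$$\frac{\Theta\,\widehat\zeta(\delta b)\,\lambda_b^{n_0-2k}}{\int\Pi_b1\,dP^+}\cdot\frac{\Theta\,b}{1-\lambda_b}\cdot\frac{F_1F_2}{b}.$$
The first factor has $C^q$ norm $O(n_0^2)$. By Lemma 5 and (12), the product has $\mathcal R_{2q-2}$ norm $O(n_0^2k^{2q})$. It thus contributes $O(n_0^2k^{2q}t^{2-2q})$.

Taking $q$ close to $2$ completes the proof. ∎

## 3. Standard facts about the billiard

Let $X$ be the collision space, with arclength coordinate $r$ and outgoing angle $\vartheta\in[-\frac\pi2,\frac\pi2]$ measured from the normal. Tangencies count as collisions. Let $T$ be the collision map, $\tau\ge\tau_{\min}>0$ the flight time, and $\tau_j=\tau\circ T^j$.

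The map $T$ preserves
$$d\nu=\frac{\cos\vartheta\,dr\,d\vartheta}{2\pi|Q|},$$
and $\mu=\nu\times du$ under the roof $\tau$. Time reversal shows that $(\tau_j)$ and $(\tau_{-j})$ have the same law.

Let $\kappa$ denote curvature. The incoming and outgoing directions have differentials $\kappa\,dr-d\vartheta$ and $\kappa\,dr+d\vartheta$. For $(r_1,\vartheta_1)=T(r,\vartheta)$ we have [CM, Chapter 2]
$$d\tau=\sin\vartheta_1\,dr_1-\sin\vartheta\,dr,\qquad -\cos\vartheta_1\,dr_1=(\cos\vartheta+\tau\kappa)\,dr+\tau\,d\vartheta.\tag{13}$$

We use three further known facts. All hold with infinite horizon.

**Long flights** ([B], [SV]). Every sufficiently long flight crosses a corridor $H$ from one side to the other. It lies in $H$ except for two end pieces of bounded length. If $\alpha$ is its angle with $H$, then
$$\tau=d_H/\alpha+O(1).\tag{14}$$

Its endpoints are thus at distance $O(\alpha)$ from $H$, and so within $O(\sqrt\alpha)$ of tangency points. In particular, $\cos\vartheta\ll\tau^{-1/2}$ at both ends. Flights crossing $H$ at angles in $d\alpha$ have measure $O(\alpha\,d\alpha)$. Hence
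$$\nu(m\le\tau<m+1)\ll m^{-3}.\tag{15}$$
It also follows that flights of length at most $m$ from a given scatterer reach only $O(m)$ scatterers in the plane.

**The Young tower** ([Y], and [C] for infinite horizon). In symbolic form, the result is as follows. There are a system $(\Omega,P)$ satisfying (A1), a return time $R=R(\omega_0)\ge1$, and curves $\gamma^u(\xi),\gamma^s(x)$ in a curvilinear rectangle in $X$, with these properties.

- **(Y1)** The $\gamma^u$ join one pair of opposite sides, and the $\gamma^s$ join the other pair. Curves of the same family coincide or are disjoint. The intersection $\gamma^u(\xi)\cap\gamma^s(x)$ is a single point $\pi(\xi.x)$.
- **(Y2)** For $j\ge0$, the map $T^j$ is smooth on each $\gamma^s$, and $T^{-j}$ is smooth on each $\gamma^u$. The images have length $O(\rho^j)$.
- **(Y3)** We have $\pi\sigma=T^R\pi$ and $P(R>n)\ll\rho^n$. The measure $\sum_{j\ge0}(T^j\pi)_*(P|_{\{R>j\}})$ is a constant multiple of $\nu$.

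As usual, null sets are discarded in the coding, and uniformly continuous functions are extended to all of $\Omega$.

**Growth and distortion** ([CM, Theorem 5.52 and Lemma 5.27]). Cut $X$ into homogeneity strips along the lines $|\vartheta|=\frac\pi2-l^{-2}$, $l\ge l_0$. Unstable curves are increasing curves in the standard unstable cone, with uniformly bounded curvature.

Let $W$ be a short unstable curve in one strip, with arclength measure $m_W$. Then $T^nW$ splits into homogeneous components $W_i$. Uniformly in $W$ and $n\ge0$:

- the Jacobian of $T^{-n}$ on $W_i$ is comparable to $j_i=|T^{-n}W_i|/|W_i|$;
- the points whose images lie within $\varepsilon$ of an end of their component have $m_W$-measure $O(\varepsilon)$.

Letting $\varepsilon\to0$ gives $\sum_ij_i\ll1$. Along $W_i$, the outgoing direction turns monotonically, at a rate bounded below, through a bounded total angle. By (14), the part of $W_i$ where $\tau>u$ therefore has length $O(1/u)$. Consequently
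$$m_W(\tau_n>u)\ll1/u\qquad(n\ge0,\ u>0).\tag{16}$$

## 4. Theorem 3 applies to the Lorentz flow

Put $\varphi=\sum_{0\le j<R}\tau_j\circ\pi$. By (Y3), the map $(\omega,u)\mapsto\Phi^u\pi\omega$ is a measure-preserving semiconjugacy from the suspension flow to $(\Phi^t,\mu)$. A function $f$ on $M$ lifts to
$$v(\omega,u)=f(\Phi^u\pi\omega)\,1_{[0,\varphi(\omega))}(u).$$

**Lemma 6.** Condition (A2) holds, and lifts of $\eta$-Hölder functions are admissible.

*Proof.* Let $1\le q<q'<2$. By (15), $\tau\in L^{q'}(\nu)$. Hölder's inequality and (Y3) give
$$\|\varphi\|_q\le\sum_j\|1_{\{R>j\}}\tau_j\circ\pi\|_q\ll\sum_jP(R>j)^{1/q-1/q'}<\infty .$$

Let $\omega\sim_k\omega'$, and let $\omega''$ have the past of $\omega$ and the future of $\omega'$. The points $\pi\sigma^{-k}\omega''$ and $\pi\sigma^{-k}\omega'$ lie on one curve $\gamma^s$. The points $\pi\sigma^{k+1}\omega''$ and $\pi\sigma^{k+1}\omega$ lie on one curve $\gamma^u$.

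By (Y2), the orbits of $\pi\omega$ and $\pi\omega'$, lifted to the plane, hit the same scatterers for $0\le j\le R$. Their $j$th collisions are $O(\rho^{k+j}+\rho^{k+R-j})$ apart. Summing over $j$ shows that all corresponding collision times differ by $O(\rho^k)$. This proves (A2).

For (2), we may assume that $\varepsilon=|z|+\rho^k\le1$. Remove $R+1\ll\varphi$ intervals of length $O(\varepsilon)$ around the collision times. For each remaining $u$, either both terms in (2) vanish, or $\Phi^{u+z}\pi\omega$ and $\Phi^u\pi\omega'$ lie on corresponding flights and are $O(\varepsilon)$ apart. The integral is thus $O(\varphi\,\varepsilon^\eta)$. ∎

**Lemma 7.** Condition (A3) holds.

*Proof.* If $y,y'$ lie on one curve $\gamma^s$, then (13) and (Y2) give
$$\sum_{j\ge0}\big(\tau_j(y')-\tau_j(y)\big)=-\int_y^{y'}\sin\vartheta\,dr,$$
with the integral taken along that curve. If they lie on one curve $\gamma^u$, the corresponding sum over $j<0$ equals $+\int_y^{y'}\sin\vartheta\,dr$.

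Hence $D$ is the integral of $\sin\vartheta\,dr$ around the quadrilateral $\Delta$ with successive corners
$$\pi(\xi.x),\quad\pi(\xi'.x),\quad\pi(\xi'.x'),\quad\pi(\xi.x').$$
By Stokes' theorem, $|D|=2\pi|Q|\,\nu(\Delta)$.

By (Y1), each family of curves is linearly ordered across the rectangle. Let $G^-(\xi)$ be the $P^-$-measure of the pasts whose curves precede $\gamma^u(\xi)$. Define $G^+(x)$ in the same way. By (Y3), $\pi_*P\le C\nu$, so every single curve has probability zero. Thus $G^-$ and $G^+$ are uniformly distributed on $[0,1]$.

The quadrilateral $\Delta$ contains the intersection of any unstable curve between its unstable sides with any stable curve between its stable sides. Using $\pi_*P\le C\nu$ and (3), we get
$$|D(\xi,\xi',x,x')|\gg|G^-(\xi)-G^-(\xi')|\;|G^+(x)-G^+(x')|.\tag{17}$$

Fix $\xi,\xi',x$ with $m=|G^-(\xi)-G^-(\xi')|>0$, as holds almost surely. The definition of $D$ gives
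$$D(\xi,\xi',x,x'')-D(\xi,\xi',x,x')=D(\xi,\xi',x',x'').$$
Let $I$ be an interval. By (17), on the set of $x'$ with $D(\xi,\xi',x,x')\in I$, the function $G^+$ varies by $O(|I|/m)$. That set therefore has measure $O(|I|/m)$.

So almost every conditional law of $D$ is absolutely continuous. Hence the law of $D$ is too. ∎

## 5. Orbits with few collisions

### 5.1 At least two collisions

**Lemma 8.** Uniformly in $s,u>0$ and $j$,
$$\nu(\tau_0>s,\ \tau_j>u)\ll\frac1{su}\Big(\frac1s+\frac1u\Big)\qquad(|j|=1),\tag{18}$$
$$\nu(\tau_0>s,\ \tau_j>u)\ll s^{-13/8}u^{-1}\qquad(|j|\ge2).\tag{19}$$

*Proof.* By time reversal we may take $j>0$. By (15) we may take $s$ and $u$ large.

For (18), the collision between the two flights is nearly grazing. So the incoming and outgoing directions lie within $O(1/s)$ and $O(1/u)$ of the same corridor direction. Hence $\cos\vartheta\ll1/s+1/u$. These two directions determine the collision on a given scatterer, and their Jacobian with respect to $(r,\vartheta)$ is $2\kappa$. This gives (18).

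For (19), we estimate $\nu(\tau_{-1}>s,\ \tau_{j-1}>u)$. A collision with $\tau_{-1}>s$ occurs within $Cs^{-1/2}$ of some $p\in\mathcal T_H$. Its incoming direction makes an angle $\alpha$ with $\pm e_H$, where $|\alpha|\le C/s$.

Fix $p$ and such a direction. Let $\Gamma\subset X$ be the arc of *all* collisions with this incoming direction within $Cs^{-1/2}$ of $p$. It has slope $d\vartheta/dr=\kappa$. Give it the measure $dz=\cos\vartheta\,dr$. Since $d\nu=dz\,d\alpha/(2\pi|Q|)$, it suffices to prove
$$\int_\Gamma1_{\{\tau_{j-1}>u\}}\,dz\ll s^{-5/8}u^{-1}.\tag{20}$$

*A dichotomy on $\Gamma$.* On $\Gamma$ we have $\cos\vartheta\ll s^{-1/2}$, and the collision point is at distance $O(1/s)$ from $H$. Count $\alpha$ as positive when the incoming velocity points out of $H$. Let $\beta$ be the outgoing angle, counted as positive when it points into $H$. Then $\cos\vartheta=\sin\frac{\alpha+\beta}2$.

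If $\beta>C'/s$ with $C'$ large, the particle enters $H$ before time $\tau_{\min}$ and must cross it. Then $\tau\ge d_H/\beta\gg\sqrt s$. Otherwise $\cos\vartheta\ll1/s$. Thus, for some $c>0$,
$$\cos\vartheta\ll s^{-1}+s^{-1/2}1_{\{\tau\ge c\sqrt s\}}\quad\text{on }\Gamma.\tag{21}$$

*Counting components.* Cut $\Gamma$ at the points whose next collision is tangential. On each component $\Gamma'$ the next scatterer is fixed, so $\tau\asymp m$ for some $m\in\{1,2,4,\dots\}$.

There are $O(m)$ components for each $m$. Indeed, each of their endpoints, apart from those of $\Gamma$, starts a flight of length $O(m)$ that ends tangentially. Only $O(m)$ scatterers can be reached in this way. The rays tangent to a given scatterer form two decreasing curves in $X$, and these meet the increasing arc $\Gamma$ boundedly often.

*Applying the growth estimate.* Each $T\Gamma'$ is an unstable curve. Its slope is
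$$\kappa(r_1)+\frac{\cos\vartheta_1}{\tau+\cos\vartheta/(2\kappa)},$$
which has bounded derivative by (13). Also by (13), the image of $dz$ has arclength density at most
$$\frac{\cos\vartheta\,\cos\vartheta_1}{2\kappa\tau}.$$

Cut $T\Gamma'$ into short curves $W$, each in one homogeneity strip. Since $\cos\vartheta_1\ll m^{-1/2}$, for large $m$ only strips with $l\gg m^{1/4}$ occur. Summing $l^{-2}$ over these gives
$$\sum_W\sup_W\cos\vartheta_1\ll m^{-1/4}.$$
The same bound holds for bounded $m$.

Apply (16), with $n=j-2$, to each $W$. By (21), the left side of (20) is at most a constant times
$$\frac1u\sum_{m\text{ dyadic}}m\cdot m^{-1}\cdot m^{-1/4}\Big(s^{-1}+s^{-1/2}1_{\{m\ge c'\sqrt s\}}\Big)\ll s^{-5/8}u^{-1}.\qquad∎$$

**Lemma 9.** For each fixed $K$, we have $\mu(2\le N_t\le K\log t)\ll t^{-13/8+\epsilon}$.

*Proof.* Since $\mu=\nu\times du$,
$$\mu(N_t=n)\le\int_{\{\tau_1+\dots+\tau_{n-1}\le t<\tau_0+\dots+\tau_n\}}\min\{\tau_0,\tau_n,t\}\,d\nu.\tag{22}$$
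Integrate (19) over $1\le u\le t$, and use (15) for $u\le1$. This gives
$$\int_{\{\tau_j>s\}}\min\{\tau_i,t\}\,d\nu\ll s^{-13/8}\log t\qquad(|i-j|\ge2,\ s\ge1).\tag{23}$$

Let $n\ge3$. On the domain of (22), some $\tau_j$ exceeds $t/(n+1)$. The index $j$ is at distance at least $2$ from $0$ or from $n$. Hence $\mu(N_t=n)\ll n^3t^{-13/8}\log t$.

Let $n=2$. The region $\max\{\tau_0,\tau_2\}>t/4$ is covered by (23). Elsewhere $\tau_1>t/2$, and we split dyadically according to $m<\max\{\tau_0,\tau_2\}\le2m$. On such a piece $t-4m<\tau_1\le t$. By (15) and (18), its measure is $O(\min\{mt^{-3},t^{-1}m^{-2}\})$. These pieces contribute at most a constant times
$$\sum_{m\text{ dyadic}}\min\{m^2t^{-3},\,t^{-1}m^{-1}\}\ll t^{-5/3}.$$
Summing over $n\le K\log t$ proves the lemma. ∎

### 5.2 Exactly one collision

An orbit in $\{N_t=1\}$ consists of two straight segments. Let $E_H$ be the subset on which the longer segment belongs to a flight crossing $H$. For large $t$, these sets partition $\{N_t=1\}$ up to a null set.

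**Lemma 10.** $\mu(E_H)=B_Ht^{-3/2}+O(t^{-5/3})$.

*Proof.* Let $\nu_H$ be the restriction of $\nu$ to collisions that end a long flight across $H$. By time reversal,
$$\mu(E_H)=2\int_0^{t/2}\nu_H(\tau_{-1}>t-u,\ \tau_0>u)\,du .$$
Put $U=t^{2/3}$. By (18), the range $u>U$ contributes $O(t^{-1}U^{-1})$.

For $u\le U$, replace the condition $\tau_{-1}>t-u$ by $\alpha<d_H/t$, where $\alpha$ is the incoming angle. By (14) and (15), the total error is $O(U^2t^{-3})$. Thus
$$\mu(E_H)=2\int_{\{\alpha<d_H/t\}}\min\{\tau,U\}\,d\nu_H+O(t^{-5/3}).\tag{24}$$

Fix a direction of travel $\pm e_H$ and a point $p\in\mathcal T_H$. Let $\ell$ be the distance from $p$ back to the preceding tangency point on the same line.

The rays that leave $H$ at angle $\alpha$ and hit the scatterer at $p$ form a parallel beam. This beam is bounded by the ray tangent to that scatterer and the ray tangent to the preceding one. Its width is $\ell\alpha+O(\alpha^2)$.

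Let $z$ be the distance from the first of these two rays, so that $d\nu=dz\,d\alpha/(2\pi|Q|)$. By Taylor's formula, the ray at distance $z$ meets the boundary at angle $\sqrt{2\kappa_pz}\,(1+O(\sqrt\alpha))$. Its outgoing angle $\beta$ therefore satisfies
$$\alpha+\beta=\sqrt{8\kappa_pz}\,\big(1+O(\sqrt\alpha)\big).$$

Suppose that $z\ge Ct^{-4/3}$, with $C$ large. Then $\beta\gg t^{-2/3}$, while the collision point is at distance $O(1/t)$ from $H$. So the particle re-enters $H$ before time $\tau_{\min}$ and crosses it. By (14),
$$\tau=\frac{d_H}{\sqrt{8\kappa_pz}}\big(1+O(t^{-1/3})\big)\le U .$$

The region $z<Ct^{-4/3}$ contributes $O(t^{-5/3})$, both to (24) and to the integral of $z^{-1/2}$. Up to $O(t^{-5/3})$, the contribution of this direction and this $p$ to (24) is therefore
$$\frac2{2\pi|Q|}\int_0^{d_H/t}\!\!\int_0^{\ell\alpha}\frac{d_H}{\sqrt{8\kappa_pz}}\,dz\,d\alpha=\frac{\sqrt2\,d_H^{5/2}}{3\pi|Q|}\sqrt{\frac\ell{\kappa_p}}\;t^{-3/2}.$$
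The two directions give $\ell=\ell_p^-$ and $\ell=\ell_p^+$. Summing over them and over $p$ proves the lemma. ∎

### 5.3 No collision

This is the corridor computation of [De], with observables included.

**Lemma 11.** For all $\eta$-Hölder $f,g$,
$$\int_{\{N_t=0\}}f\cdot g\circ\Phi^t\,d\mu=a_{f,g}(t)\,t^{-1}+O(t^{-1-\eta}).$$

*Proof.* For large $t$, a free segment of length $t$ belongs to a flight crossing a corridor $H$. The segments that start or finish on one of the bounded end pieces have measure $O(\nu(\tau>t))=O(t^{-2})$. The others lie in $H$. Conversely, every segment in $H$ is free.

Parametrize the segments in $H$ by their approximate direction $e=\pm e_H$, their initial longitudinal coordinate $x\in[0,\ell_H)$, and their initial and final heights $y_0,y_1\in(0,d_H)$. The angle with $e$ satisfies $\sin\alpha=(y_1-y_0)/t$. Hence
$$d\mu=\frac{1+O(t^{-2})}{2\pi|Q|\,t}\,dx\,dy_0\,dy_1 .$$
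The velocity is $e+O(1/t)$, and the final longitudinal coordinate is $x+t+O(1/t)$. The lemma follows from Hölder continuity. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 1.** Lift $f$, $g$ and $N_t$ to the suspension. Let
$$\mathcal E=\{(\omega,u):u+t<\varphi(\omega)\}$$
be the event that there is no return to the base by time $t$. By Lemmas 6 and 7, Theorem 3 applies. It shows that $C_{f,g}(t)$ equals the integral of $f\cdot g\circ\Phi^t$ over $\mathcal E$, up to $O(t^{-2+\epsilon})$.

We compare $\mathcal E$ with $\{N_t\le1\}$. Every return is a collision, so on $\{N_t\le1\}\setminus\mathcal E$ there is exactly one return. Apply (9) with $n=1$ to the lifts of the constant function $1$. It shows that this set has measure $O(t^{-2+\epsilon})$.

On $\mathcal E$ we have $N_t\le R$. Hence $\mathcal E\setminus\{N_t\le1\}$ has measure at most
$$\mu(2\le N_t\le K\log t)+\frac{\mathbb E[\varphi\,1_{\{R>K\log t\}}]}{\mathbb E\varphi}.$$
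The first term is $O(t^{-13/8+\epsilon})$ by Lemma 9. For large $K$, the second is $O(t^{-2})$ by Hölder's inequality and (Y3). This proves (a).

Part (b) follows from (a) and Lemma 10. Part (c) follows from (b) and Lemma 11. Lemma 11 with $f=g=1$ gives $\mu(N_t=0)=A/t+O(t^{-2})$, so (b) implies (1). ∎

**Proof of Theorem 2.** The components of the velocity are Lipschitz on $Q\times S^1$ and have mean zero, so Theorem 1(a) applies. By Lemma 11, the set $\{N_t=0\}$ contributes
$$t^{-1}\sum_HA_H\,e_H\otimes e_H+O(t^{-2}).$$

On $E_H$, the collision adjoins a flight of length at least $t/2$, so the deflection is $O(t^{-1/2})$. Thus $\mathbf v_0\otimes\mathbf v_t=e_H\otimes e_H+O(t^{-1/2})$ there. By Lemma 10, the set $\{N_t=1\}$ contributes
$$t^{-3/2}\sum_HB_H\,e_H\otimes e_H+O(t^{-5/3}).$$
This proves the expansion. For $f=g=\mathbf v_0\cdot e_H$, it also shows that the integral in Theorem 1(b) is asymptotic to a positive multiple of $t^{-3/2}$.

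Finally, take the trace. For $s\ge1$,
$$C(s):=\int\mathbf v_0\cdot\mathbf v_s\,d\mu=As^{-1}+Bs^{-3/2}+O(s^{-13/8+\epsilon}).$$
By stationarity, the mean square displacement is $2\int_0^t(t-s)C(s)\,ds$. We have
$$\int_1^t\frac{t-s}{s}\,ds=t\log t-t+1,\qquad\int_1^t\frac{t-s}{s^{3/2}}\,ds=2t-4\sqrt t+2 .$$
The error term and the range $s\le1$ contribute a constant multiple of $t$, plus $O(t^{3/8+\epsilon})$. This gives the stated formula. ∎
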